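\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sM}{\mathscr M}
\newcommand{\sO}{\mathscr O}
\newcommand{\RR}{\mathrm R}
\newcommand{\shom}{\mathscr H\!om}
\DeclareMathOperator{\SSi}{SS}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\chv}{char}
\DeclareMathOperator{\hchv}{hypchar}
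\DeclareMathOperator{\rchv}{rchar}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{A Lax--Mizohata theorem for D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kashiwara--Schapira bound for the microsupport of hyperfunction solutions is an equality generically for every coherent D-module, and everywhere for nondegenerate determined systems.
As an application, we show that hyperbolicity is necessary for the Cauchy problem when the data lie on submanifolds of maximal codimension, and that it need not be necessary otherwise.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $M$ be a real analytic manifold, $X$ a complexification and $\sM$ a coherent $\sD_X$-module, that is, a possibly overdetermined linear system with analytic coefficients.
The microsupport of its holomorphic solutions is known exactly: it is the characteristic variety $\chv(\sM)$.
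For hyperfunction and real analytic solutions, Kashiwara and Schapira \cite{KS79,KS90}, extending \cite{BS73}, proved that the microsupport is \emph{contained} in a set $\hchv(\sM)\subset T^*M$. They deduced that the Cauchy problem is well posed on every submanifold whose nonzero conormals avoid this set.

The converse problem is to decide whether this inclusion is an equality, and whether this hyperbolicity condition is necessary.
For single equations and Kowalevskian systems, the necessity of real characteristic roots is the theorem of Lax and Mizohata \cite{La57,Mi61}. See \cite{Ni78} for analytic and Gevrey classes, and \cite{Kn75,Kt81} for the related study of boundary values of solutions.
Overdetermined systems with constant coefficients are treated by Fourier analysis in \cite{Eh70,Na90}.
For general systems we know only of upper bounds in the literature, including the refinements in \cite{MM05} and the recent survey \cite{Sc26}.
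We answer both questions here, with no hypothesis on multiplicities or lower order terms.

In {\bf Section~1}, we attach to $\sM$ a closed conic set $\rchv(\sM)\subset\hchv(\sM)$, made of real parts of complex characteristic covectors over real points, and we compare the two sets.

In {\bf Section~2}, we prove that $\rchv(\sM)$ is a lower bound.
Denote by $\Sol_\sF$ the complex of solutions of $\sM$ with values in $\sF$. If $\sF$ is the sheaf of analytic functions or of hyperfunctions, then, outside the zero-section,
\begin{equation}\label{eq:intro}
\rchv(\sM)\subset\SSi(\Sol_\sF)\subset\hchv(\sM).
\end{equation}
The idea is as follows. Passing from $X$ to $M$ amounts microlocally to a direct image by the non-proper map $\zeta\mapsto\re\zeta$. A class supported on a single ray does not see this lack of properness, and microfunctions provide such classes.

In {\bf Section~3}, we obtain the following results.

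(1) For every coherent $\sM$, both inclusions in \eqref{eq:intro} are equalities over the complement of a nowhere dense analytic subset of $M$. They are equalities everywhere if $\chv(\sM)$ is a hypersurface containing no fibre of $T^*X$ (Theorem~\ref{th:sharp}).

(2) Assume that $\chv(\sM)$ has pure codimension $r$. A non-characteristic submanifold of codimension $r$ is hyperbolic if and only if the Cauchy problem is well posed on it and on its small translates (Theorem~\ref{th:LM}).

(3) Each inclusion in \eqref{eq:intro} can be strict, already for two commuting equations. In particular, the Cauchy problem can be well posed on a family of parallel non-characteristic hypersurfaces which are not hyperbolic (Examples~\ref{ex:1} and~\ref{ex:2}).

Thus the exceptional set in (1) cannot be removed. We do not give a formula for the microsupport over it.

\section{Characteristic varieties}

\subsection{Notation and background}

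We follow the notation of \cite{KS90}. Set $n=\dim M$ and $V=\chv(\sM)$, a closed $\C^\times$-conic involutive analytic subset of $T^*X$.
We write $\pi$ for the projection of any cotangent bundle and $V_z$ for the fibre of $V$ over $z$. A dot indicates that the zero-section is removed.
\emph{All comparisons of subsets of $T^*M$ are made in $\dot T^*M$.}
The proofs are local, so we omit orientation sheaves.

We identify $T^*X$ with the real cotangent bundle of $X$ by $\zeta\mapsto\re\langle\zeta,dz\rangle$.
For $x\in M$, we have $T^*_xX=T^*_xM\otimes\C$. Hence a point $p=(x;\zeta)$ over $M$ has a real part $\re p=(x;\re\zeta)\in T^*M$.

Let $\sA$ and $\sB$ be the sheaves of analytic functions and of hyperfunctions on $M$.
A \emph{class of functions} is a $\sD_X|_M$-module $\sF$ with $\sA\subset\sF\subset\sB$. Examples are smooth functions, Gevrey functions and distributions. We set
\[
F=\RR\shom_{\sD_X}(\sM,\sO_X),\qquad \Sol_\sF=\RR\shom_{\sD_X}(\sM,\sF).
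\]
Then $\Sol_\sA=F|_M$ and $\Sol_\sB=\RR\Gamma_M(F)|_M[n]$. The canonical morphism between them is induced by the inclusion $\sA\subset\sB$, so it factors through $\Sol_\sF$.

\begin{theorem}[{\cite[Prop.~6.2.4, Cor.~6.4.4]{KS90}}]\label{th:KS}
Let $Z=\{b=0\}$ in a real manifold with coordinates $(a,b)$, and let $G$ be a bounded complex of sheaves on that manifold.
If $(a_0;\alpha_0)$ belongs to $\SSi(G|_Z)$ or to $\SSi(\RR\Gamma_Z(G)|_Z)$, there is a sequence $(a_k,b_k;\alpha_k,\beta_k)\in\SSi(G)$ with $(a_k,b_k;\alpha_k)\to(a_0,0;\alpha_0)$ and $|b_k||\beta_k|\to0$.
\end{theorem}

By definition, $(x;\theta)$ belongs to the \emph{hyperbolic characteristic variety} $\hchv(\sM)$ if there is a sequence $(z_k;\zeta_k)\in V$ such that
\begin{equation}\label{eq:hyp}
z_k\to x,\qquad \re\zeta_k\to\theta,\qquad |\im z_k|\,|\zeta_k|\to0.
\end{equation}
This set is closed and conic. Since $\SSi(F)=V$ by \cite[Thm.~11.3.3]{KS90}, Theorem~\ref{th:KS} gives
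\begin{equation}\label{eq:upper}
\SSi(\Sol_\sA)\cup\SSi(\Sol_\sB)\subset\hchv(\sM).
\end{equation}

\subsection{The real part of the characteristic variety}

\begin{definition}
Let $V^{\rm s}$ be the set of points of $V\cap\dot T^*X$ at which $V$ is smooth and $\pi|_V$ is a submersion. We set
\[
\rchv(\sM)=\overline{\{\re p\,;\ p\in V^{\rm s},\ \pi(p)\in M\}}.
\]
\end{definition}

This set is invariant under $\R^\times$.
Let $W\subset P^*X$ be the projectivization of $V$.
We say that $V$ is \emph{equidimensional} over an open set if, for each irreducible component $W_i$ of $W$, the nonempty fibres of $W_i$ over that set have dimension $\dim W_i-n$.

\begin{lemma}\label{le:equi}
If $V$ is equidimensional near $x\in M$, then $\re V_x\subset\rchv(\sM)$.
\end{lemma}

\begin{proof}
Let $w\in W_i$ lie over $x$, and set $d=\dim W_i-n$.
By Remmert's open mapping theorem, $\pi|_{W_i}$ is open.
Hence the set $W_i'$ of points of $W_i$ which do not come from $V^{\rm s}$ is a proper analytic subset.
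The points $z$ over which $W_i'$ has a fibre of dimension $\geq d$ form a nowhere dense analytic subset of $X$, whose trace on $M$ is nowhere dense.
Choose a real $x'$ outside this set and close to $x$.
The fibre of $W_i$ over $x'$ passes close to $w$ and has pure dimension $d$. It therefore contains points close to $w$ which are not in $W_i'$.
\end{proof}

\begin{proposition}\label{pr:generic}
There is a nowhere dense closed analytic subset $S\subset X$ such that $\rchv(\sM)=\hchv(\sM)$ over $M\setminus S$.
\end{proposition}

\begin{proof}
The inclusion $\rchv(\sM)\subset\hchv(\sM)$ holds everywhere: take constant sequences in \eqref{eq:hyp}.

Let $S$ be the union of the set given by Proposition~\ref{pr:lip} and of the nowhere dense analytic set over which some $W_i$ has a nonempty fibre of dimension $>\dim W_i-n$.
Let $x\in M\setminus S$ and let $(z_k;\zeta_k)$ satisfy \eqref{eq:hyp}.
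By Proposition~\ref{pr:lip}, there are $\zeta'_k\in V_{\re z_k}$ with
\[
|\zeta'_k-\zeta_k|\leq C\,|\im z_k|\,|\zeta_k|\to0.
\]
The points $(\re z_k;\re\zeta'_k)$ tend to $(x;\theta)$ and lie in $\rchv(\sM)$ by Lemma~\ref{le:equi}.
\end{proof}

\subsection{Real characteristic roots}

Let $0<r<n$. Choose coordinates $(t,y)\in\R^r\times\R^{n-r}$ on $M$, with dual coordinates $(\tau,\xi)$.
Consider the following conditions, for $z$ near $0$:
\begin{gather}
\text{$V$ has pure codimension $r$, and $|\tau|\leq C|\xi|$ on $V$;}\label{eq:pure}\\
\text{if $(z;\tau,\xi)\in V$ and $z,\xi$ are real, then $\tau$ is real.}\label{eq:real}
\end{gather}
The inequality in \eqref{eq:pure} means that $\{t=0\}\subset X$ is non-characteristic at $0$.
For one equation, the next lemma is in \cite{BS73}, where it is credited to Kashiwara.

\begin{lemma}\label{le:roots}
Under \eqref{eq:pure} and \eqref{eq:real}, no covector $(0;\tau,0)$ with $\tau\neq0$ lies in $\hchv(\sM)$.
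\end{lemma}

\begin{proof}
The set $V$ is a finite branched covering of the space of the variables $a=(z,\xi)$.
The values of $\tau_j$ on a fibre are thus the roots of a monic polynomial whose coefficients are holomorphic in $a$.
Hence the maximum $u(a)$ of $|\im\tau_j|$ on the fibre is continuous and plurisubharmonic. It vanishes for real $a$.

Let $\re z$ be near $0$, let $|\re\xi|=1$ and let $e$ be a real unit vector.
The function $\lambda\mapsto u(\re a+\lambda e)$ is subharmonic and uniformly bounded on a fixed disc, and it vanishes on the real axis.
Comparison with harmonic measure on the half-discs bounds it by $C|\im\lambda|$ on a smaller disc. Therefore $u(a)\leq C|\im a|$ for small $\im a$.

By homogeneity, and using $|\tau|\leq C|\xi|$ when $|\im\xi|/|\xi|$ is not small, we get $|\im\tau|\leq C(|\im z||\xi|+|\im\xi|)$ on $V$.
Multiplying covectors by $i$ gives
\[
|\re\tau|\leq C\bigl(|\im z||\xi|+|\re\xi|\bigr)\quad\text{on }V.
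\]
The result now follows from \eqref{eq:hyp}.
\end{proof}

\section{A lower bound for the microsupport}

\subsection{Microlocalization}

Let $N\subset M$ be an analytic submanifold of codimension $r$ and let $Y\subset X$ be its complexification.
A point $p$ over $N$ lies in $T^*_NX$ if and only if $\re p\in T^*_NM$. We have the two restriction maps
\[
\varpi=\re\colon T^*_NX\to T^*_NM,\qquad \rho\colon Y\times_XT^*X\to T^*Y,
\]
and $\rho^{-1}(T^*_NY)=T^*_NX$.

Denote by $\mu_N$ Sato's microlocalization along $N$, in $M$ or in $X$.
For a complex $G$ on $M$, one has $\supp\mu_NG\subset\SSi(G)$ by \cite[Cor.~5.4.10]{KS90}. There is also Sato's distinguished triangle \cite[\S4.3]{KS90}
\begin{equation}\label{eq:sato}
G|_N\to\RR\Gamma_N(G)|_N[r]\to\RR\dot\pi_*\mu_NG[r]\xrightarrow{+1}.
\end{equation}
Apply \cite[Prop.~4.3.5]{KS90} to the embedding $M\hookrightarrow X$. It says that the canonical morphism $\RR\varpi_!\mu_NF\to\RR\varpi_*\mu_NF$ factors through $\mu_N(F|_M[-n])\to\mu_N(\RR\Gamma_M(F)|_M)$.
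Hence, for every class of functions $\sF$, the shift of this morphism by $n$ factors as
\begin{equation}\label{eq:factor}
\RR\varpi_!\mu_NF[n]\to\mu_N(\Sol_\sF)\to\RR\varpi_*\mu_NF[n].
\end{equation}

Let $\sE_X$ be the sheaf of microdifferential operators and $\sC_N$ the sheaf of microfunctions on $T^*_NY$.
We need the division theorem of Kashiwara and Kawai. See \cite{KK72} and \cite[\S6]{KS79} for (ii), and \cite[Ch.~II, \S3]{Sc85} for (i).

\begin{theorem}\label{th:div}
Let $U\subset\dot T^*X$ and $U'\subset\dot T^*Y$ be open. Assume that $\rho$ induces a finite map from $V_U=V\cap U\cap(Y\times_XT^*X)$ to $U'$.
\begin{enumerate}[\rm(i)]
\item The module $\sM_U=\rho_*\bigl((\sE_{Y\to X}\otimes_{\pi^{-1}\sD_X}\pi^{-1}\sM)|_{V_U}\bigr)$ is coherent over $\sE_Y$, and its support is $\rho(V_U)$.
\item On $U'\cap T^*_NY$, one has $\RR\rho_*(\mu_NF|_U)[n+r]\simeq\RR\shom_{\sE_Y}(\sM_U,\sC_N)$.
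\end{enumerate}
\end{theorem}

\subsection{Classes supported on a ray}

\begin{proposition}\label{pr:key}
Let $p\in V\cap T^*_NX$ with $\re p\neq0$. Assume that
\begin{enumerate}[\rm(a)]
\item $\dim_pV=2n-r$,
\item $p$ is isolated in $V\cap\rho^{-1}(\rho(p))$.
\end{enumerate}
Let $\sF$ be a class of functions. Then $\re p\in\SSi(\Sol_\sF)$, and $\RR\dot\pi_*\mu_N(\Sol_\sF)$ vanishes on no neighborhood of $\pi(p)$ in $N$.
\end{proposition}

\begin{proof}
(i) Set $p'=\rho(p)$. Since $V$ is conic, (b) implies that $p'$ is not in the zero-section.
By (b), we may choose neighborhoods $U$ of $p$ and $U'$ of $p'$ as in Theorem~\ref{th:div}, such that $p$ is the only point of $V_U$ over $p'$.
By (a), $\dim_pV_U\geq2n-2r=\dim T^*Y$. Since $\rho$ is finite on $V_U$, the support of $\sM_U$ is a neighborhood of $p'$.

A coherent $\sE_Y$-module is locally free outside a nowhere dense analytic set, because the same holds for an associated graded module.
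Such a set contains no open subset of the maximal totally real submanifold $T^*_NY$.
Thus there are points $q'\in T^*_NY$, arbitrarily close to $p'$, near which $\sM_U$ is free of some rank $k>0$.

\smallskip\noindent
(ii) Set $G=\mu_NF[n+r]$. Its support lies in $V$, so $\rho$ is finite on the support of $G|_U$.
By Theorem~\ref{th:div}, $G|_U$ is concentrated in degree $0$ over a neighborhood of $q'$, with direct image $\sC_N^k$.

There is a nonzero microfunction supported on the ray $\R_{>0}q'$, namely
$(\langle y,\eta\rangle+i|y|^2+i0)^{-1}$ in coordinates centered at $\pi(q')$, for a suitable $\eta$.
It gives a nonzero germ $s\in H^0(G)_q$ at some point $q\in V_U$ over $q'$.
Near $q$, the set $V\cap\rho^{-1}(\R_{>0}q')$ is the ray $\ell=\R_{>0}q$, so $s$ is supported on $\ell$.
Note that $q\to p$ when $q'\to p'$. In particular, we may assume $\re q\neq0$.

The ray $\ell$ is closed in $\Omega=\varpi^{-1}(\dot T^*_NM)$.
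Since $G$ is conic, it is concentrated in degree $0$ near $\ell$, and $s$ defines a morphism $\C_\ell\to G|_\Omega$.

\smallskip\noindent
(iii) The map $\varpi$ sends $\ell$ homeomorphically onto the closed ray $\ell'=\R_{>0}\re q$ of $\dot T^*_NM$.
Hence $\RR\varpi_!\C_\ell\simeq\RR\varpi_*\C_\ell\simeq\C_{\ell'}$. By \eqref{eq:factor}, we get morphisms on $\dot T^*_NM$
\[
\C_{\ell'}\to\RR\varpi_!G\to\mu_N(\Sol_\sF)[r]\to\RR\varpi_*G.
\]
Take stalks at $\re q$ and compose with the restriction $H^0(\RR\varpi_*G)_{\re q}\to H^0(G)_q$. The image of $1$ is $s\neq0$.

Therefore the image of the global section $1$ of $\C_{\ell'}$ is a class in $H^r(\dot T^*_NM;\mu_N\Sol_\sF)$ whose germ at $\re q$ is nonzero.
It follows that $\re q\in\SSi(\Sol_\sF)$ and that $\RR\dot\pi_*\mu_N(\Sol_\sF)$ has a nonzero stalk at $\pi(q)$.
To conclude, let $q$ tend to $p$.
\end{proof}

\subsection{Real foliations}

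Proposition~\ref{pr:key} does not apply to the conormal bundle of a real foliation.
In that case we use the structure theorem of Sato, Kawai and Kashiwara.
Let $\sE^\infty_X$ be the sheaf of infinite order microdifferential operators on $P^*X$. For $0\leq r<n$, set $E=\{\zeta_1=\dots=\zeta_r=0\}$.

\begin{theorem}[{\cite[Ch.~II, \S3.4, \S5.3]{SKK73}}]\label{th:SKK}
Assume that $E$ is an irreducible component of $V$.
Outside a nowhere dense analytic subset of the projectivization of $E$, the module $\sE^\infty_X\otimes\sM$ is locally a nonzero direct summand of a finite sum of copies of $\sE^\infty_X/\sum_{j\leq r}\sE^\infty_X\partial_j$.
\end{theorem}

\begin{lemma}\label{le:fol}
Assume that the coordinates are real on $M$ and that $E$ is an irreducible component of $V$. Then $E\cap T^*M\subset\SSi(\Sol_\sA)\cap\SSi(\Sol_\sB)$.
\end{lemma}

\begin{proof}
The real points $(x;\theta)\in E$ at which Theorem~\ref{th:SKK} applies are dense in $E\cap T^*M$.
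It is enough to find points of both microsupports arbitrarily close to such a point.

\smallskip\noindent
(i) Near $(x;\theta)$ there is a $\sD_X$-linear map $\varphi\colon\sM\to\sE^\infty_X/\sum_{j\leq r}\sE^\infty_X\partial_j$ and a section $m$ with $\varphi(m)\neq0$.
Represent $\varphi(m)$ by an operator with symbol $\sum_{k\in\mathbb Z}a_k(z,\zeta)$, where $a_k$ is homogeneous of degree $k$ and independent of $\zeta_1,\dots,\zeta_r$.
Choose a real $\eta\in E_x$, close to $\theta$, such that the functions $a_k(\cdot,\eta)$ are not all zero.

For $c$ real and close to $\langle x,\eta\rangle$, set $w=\langle z,\eta\rangle-c$ and $Z_c=\{w=0\}$, inside a small ball centered at $x$.
Let $\mathscr L_c$ be the sheaf on $Z_c$ of expressions $g+h\log w$, taken modulo holomorphic functions, where $h$ is holomorphic and $g$ is holomorphic off $Z_c$.
It is an $\sE^\infty_X$-module \cite[Ch.~II, \S1]{SKK73}.
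Since $\partial_j\log w=0$ for $j\leq r$, the formula $m'\mapsto\varphi(m')\log w$ defines a morphism $u_c\colon\sM\to\mathscr L_c$.
One has $u_c(m)=g+h\log w$, with
\[
g=\sum_{k\geq1}(-1)^{k-1}(k-1)!\,a_k(z,\eta)\,w^{-k},\qquad
h=\sum_{k\geq0}a_{-k}(z,\eta)\,\frac{w^k}{k!}.
\]

Suppose that $u_c(m)=0$ for all $c$ in a real interval. Then $h$ vanishes identically in $(z,c)$.
The negative Laurent coefficients of $g$ along $Z_c$ are holomorphic in $c$ and vanish on that interval, so $g$ is holomorphic in $(z,c)$.
For fixed $z$, the series $g$ is a principal part in $c$, so $g=0$.
This contradicts the choice of $\eta$.

Hence $u_c(m)\neq0$ for some $c$ arbitrarily close to $\langle x,\eta\rangle$.
By analytic continuation, its germ is nonzero at every point of $Z_c$, and in particular at a real point $x'$ close to $x$.

\smallskip\noindent
(ii) Set $M_+=M\cap\{w\geq0\}$ and cut the logarithm along $w\geq0$.
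The difference of the two boundary values embeds $\mathscr L_{c,x'}$ into $(\Gamma_{M_+}\sB)_{x'}$. Thus $H^0_{M_+}(\Sol_\sB)_{x'}\neq0$.

Restriction to $M\setminus M_+$ embeds $\mathscr L_{c,x'}$ into $H^1_{M_+}(\sA)_{x'}$. Since $(\Gamma_{M_+}\sA)_{x'}=0$,
\[
H^1_{M_+}(\Sol_\sA)_{x'}\simeq\operatorname{Hom}_{\sD_{X,x'}}\bigl(\sM_{x'},H^1_{M_+}(\sA)_{x'}\bigr)\neq0.
\]
Therefore $(x';\eta)$ lies in both microsupports.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{th:lower}
Let $\sM$ be a coherent $\sD_X$-module.
\begin{enumerate}[\rm(i)]
\item One has $\rchv(\sM)\subset\SSi(\Sol_\sA)\cap\SSi(\Sol_\sB)$.
\item For every class of functions $\sF$, one has $\rchv(\sM)\setminus V\subset\SSi(\Sol_\sF)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p=(x;\zeta)\in V^{\rm s}$ with $x\in M$, and let $r$ be the codimension of $V$ at $p$.
The fibre $V_x$ is smooth of codimension $r$ at $\zeta$.
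We call $p$ \emph{transverse} if $\re\zeta\notin T_\zeta V_x$.

\smallskip\noindent
(a) Assume that $p$ is transverse.
Complete $\re\zeta$, by real covectors, to a basis of $T^*_xX/T_\zeta V_x$.
This gives a real subspace $L\ni\re\zeta$ of dimension $r$ with $(L\otimes\C)\oplus T_\zeta V_x=T^*_xX$.
Choose $N$ through $x$ with conormal space $L$.
Then Proposition~\ref{pr:key} applies, and $\re p\in\SSi(\Sol_\sF)$ for every $\sF$.
Since microsupports are closed, the same holds when $p$ is a limit of transverse points.

\smallskip\noindent
(b) Assume that no point over $M$ near $p$ is transverse.
Let $x'$ be real and near $x$, and let $\Sigma$ be the connected piece of $V_{x'}$ near $\zeta$.
Since $V$ is conic, $\zeta'\in T_{\zeta'}\Sigma$ for $\zeta'\in\Sigma$. Hence $\overline{\zeta'}=2\re\zeta'-\zeta'$ also lies in $T_{\zeta'}\Sigma$.

If $f$ is one of the local equations of $\Sigma$, the function $df_{\zeta'}(\overline{\zeta''})$ on $\Sigma\times\Sigma$ is holomorphic in $\zeta'$, antiholomorphic in $\zeta''$ and zero on the diagonal. It is therefore zero.
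Thus $T_{\zeta'}\Sigma$ contains the conjugate of the linear span of $\Sigma$.
Comparing dimensions, we find that $\Sigma$ is open in its span and that this span is stable under conjugation.

Take a holomorphic section $\zeta(z)$ of $V$ through $p$ and set $E_z=T_{\zeta(z)}V_z$.
This is a holomorphic subbundle of $T^*X$, real over $M$.
Near $p$, its equations vanish on the part of $V$ over $M$, hence on $V$.
So $E=V$ near $p$, and $E$ is an irreducible component of $V$ over a neighborhood of $x$.
As $E$ is involutive, the Frobenius theorem gives real analytic coordinates in which $E=\{\zeta_1=\dots=\zeta_r=0\}$.
Then $\re p\in E\cap T^*M$. Consequently $\re p\in V$, and Lemma~\ref{le:fol} gives $\re p\in\SSi(\Sol_\sA)\cap\SSi(\Sol_\sB)$.

\smallskip\noindent
Both assertions follow from (a) and (b) by taking closures.
\end{proof}

\section{Necessity of hyperbolicity}

\subsection{The microsupport of solutions}

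\begin{theorem}\label{th:sharp}
Let $\sM$ be a coherent $\sD_X$-module. The equalities
\[
\rchv(\sM)=\SSi(\Sol_\sA)=\SSi(\Sol_\sB)=\hchv(\sM)
\]
hold in $\dot T^*M$
\begin{enumerate}[\rm(i)]
\item over the complement of a nowhere dense closed analytic subset of $M$,
\item over all of $M$, if $V$ has pure codimension one and contains no fibre of $T^*X$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{th:lower} and \eqref{eq:upper}, we need only prove $\hchv(\sM)\subset\rchv(\sM)$.
In case (i), this is Proposition~\ref{pr:generic}.

In case (ii), we may assume $n\geq2$, since otherwise $V$ lies in the zero-section.
The hypothesis implies that $V$ is equidimensional. By Lemma~\ref{le:equi}, $\re V_x\subset\rchv(\sM)$ for all $x\in M$.
Take a nonzero covector outside $\rchv(\sM)$, and choose coordinates $(t,y)$ in which it is $(0;dt)$.
Being real, it is not in $V$, so \eqref{eq:pure} holds with $r=1$.

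Let $(x;\tau,\xi)\in V$, with $x$ real and near $0$, and $\xi$ real.
The real part of $(x;-i\tau,-i\xi)\in V$ is $(x;(\im\tau)\,dt)$. Since $(x;\pm dt)\notin\rchv(\sM)$, we get $\im\tau=0$.
This is \eqref{eq:real}, and Lemma~\ref{le:roots} gives $(0;dt)\notin\hchv(\sM)$.
\end{proof}

Case (ii) covers every equation whose principal symbol vanishes identically on no fibre, and every Kowalevskian system.

\subsection{The Cauchy problem}

If $Y$ is non-characteristic, the Cauchy--Kowalevski--Kashiwara theorem identifies $\RR\Gamma_N(\Sol_\sB)|_N[r]$ with the complex of hyperfunction solutions of the induced system $\sM_Y$.
The first arrow of \eqref{eq:sato} then becomes the trace morphism
\begin{equation}\label{eq:trace}
\RR\shom_{\sD_X}(\sM,\sB_M)|_N\to\RR\shom_{\sD_Y}(\sM_Y,\sB_N),
\end{equation}
see \cite[\S11.5]{KS90} or \cite[\S4]{Sc26}.
The Cauchy problem on $N$ is \emph{well posed} if \eqref{eq:trace} is an isomorphism, that is, if $\RR\dot\pi_*\mu_N(\Sol_\sB)=0$.

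\begin{theorem}\label{th:LM}
Let $(t,y)\in\R^r\times\R^{n-r}$ be coordinates on $M$, with $0<r<n$, and set $N_c=\{t=c\}$.
Assume that $V$ has pure codimension $r$ and that the complexification of $N_0$ is non-characteristic.
The following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item No nonzero conormal to $N_0$ at $0$ lies in $\hchv(\sM)$.
\item For some class of functions $\sF$, no nonzero conormal to $N_0$ at $0$ lies in $\SSi(\Sol_\sF)$.
\item In a neighborhood of $0$, the Cauchy problem is well posed on every $N_c$.
\item The characteristic roots are real, in the sense of \eqref{eq:real}.
\end{enumerate}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b) and (a)$\Rightarrow$(c) are the theorem of Kashiwara and Schapira. They follow from \eqref{eq:upper} and \eqref{eq:sato}, since (a) persists at nearby points.

\smallskip\noindent
(b) or (c)$\Rightarrow$(d). In both cases there is a class $\sF$ such that $\RR\dot\pi_*\mu_{N_c}(\Sol_\sF)=0$ in a fixed neighborhood of $0$, for all $c$.
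Let $(x;\tau,\xi)\in V$, with $x\in N_c$ in this neighborhood and $\xi$ real.
Then $p=(x;-i\tau,-i\xi)$ lies in $V\cap T^*_{N_c}X$, and $\re p=(x;\im\tau,0)$.
Hypotheses (a) and (b) of Proposition~\ref{pr:key} hold by \eqref{eq:pure}. That proposition forces $\im\tau=0$.

\smallskip\noindent
(d)$\Rightarrow$(a) is Lemma~\ref{le:roots}.
\end{proof}

In particular, for such a system, propagation of the solution complex in any one class of functions implies well-posedness in hyperfunctions.

\subsection{Examples}

Both examples contain the Cauchy--Riemann operator $Q=\partial_s-i\partial_t$ in the variable $w=t+is$, and concern the covector $\theta=(0;dt+ds)$.
In both, $\sM=\sD_X/(\sD_XP+\sD_XQ)$, where $P$ commutes with $Q$ and the two principal symbols form a regular sequence.
Hence $V$ is the set of their common zeros. It is equidimensional of codimension two, and the hypersurfaces $\{t+s=c\}$ are non-characteristic.

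\subsubsection{The upper bound may be strict}

\begin{example}\label{ex:1}
On $\R^4$, with coordinates $(t,s,y,x)$ and dual coordinates $(\tau,\sigma,\eta,\xi)$, let $P=\partial_t^2-x\partial_y^2$. Then
\[
V=\{\sigma=i\tau,\ \tau^2=x\eta^2\}.
\]
We claim that $\theta$ lies in $\hchv(\sM)$, but in neither $\SSi(\Sol_\sA)$ nor $\SSi(\Sol_\sB)$.

\smallskip\noindent
(i) The points with $t=s=y=0$, $x=2i/k^2$ and $(\tau,\sigma,\eta,\xi)=(1-i,1+i,ik,0)$ lie in $V$ and satisfy \eqref{eq:hyp}. Hence $\theta\in\hchv(\sM)$.

\smallskip\noindent
(ii) We pass from $X$ to $M$ in two steps, through $X_1=\{\im x=0\}$.
The variables $\tau,\sigma,\eta$ are tangential for $X_1$, and the equations of $V$ do not involve $\xi$.
By Theorem~\ref{th:KS}, the microsupports of $F|_{X_1}$ and of $\RR\Gamma_{X_1}(F)|_{X_1}$ satisfy these same equations, now with $x$ real.

Apply Theorem~\ref{th:KS} again, to $M\subset X_1$. If $\theta$ belonged to $\SSi(\Sol_\sA)$ or to $\SSi(\Sol_\sB)$, there would be a sequence with
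\begin{equation}\label{eq:seq}
x_k\in\R,\qquad x_k\to0,\qquad \tau_k\to1-i,\qquad \re\eta_k\to0,\qquad \tau_k^2=x_k\eta_k^2.
\end{equation}
Since $\tau_k^2\to-2i$ and $x_k$ is real, $|\im\eta_k|/|\re\eta_k|\to1$. Hence $\eta_k\to0$ and $\tau_k\to0$, a contradiction.

By \eqref{eq:sato}, the Cauchy problem is well posed near $0$ on all the hypersurfaces $\{t+s=c\}$.
By (i) and invariance under translations in $(t,s,y)$, each of them fails to be hyperbolic along $x=0$.
Thus the exceptional set in Theorem~\ref{th:sharp}~(i) may have codimension one, and the condition on the codimension in Theorem~\ref{th:LM} cannot be dropped.
\end{example}

\subsubsection{The lower bound may be strict}

\begin{example}\label{ex:2}
On $\R^3$, with coordinates $(t,s,x)$, let $P=\partial_t^2-4x\partial_x^2-2\partial_x$. Then
\[
V=\{\sigma=i\tau,\ \tau^2=4x\xi^2\}.
\]
Since \eqref{eq:seq} is impossible with $\eta_k=2\xi_k$, we have $\theta\notin\rchv(\sM)$. We claim that $\theta\in\SSi(\Sol_\sA)$.

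\smallskip\noindent
(i) Suppose not, and set $\Omega=\{t+s<0\}$.
The system induced on the non-characteristic line $\{t=s=0\}$ is free of rank two. Hence $\Sol_\sA$ is a sheaf in degree $0$, by the Cauchy--Kowalevski--Kashiwara theorem and translation invariance in $(t,s)$.
Our assumption then gives $\varinjlim H^1(\Omega\cap B;\Sol_\sA)=0$, where $B$ ranges over the neighborhoods of $0$.

The function $u=2w/(w^2-x)$ is a solution outside the two curves
\[
\Gamma_1=\{s=0,\ x=t^2\},\qquad \Gamma_2=\{t=0,\ x=-s^2\},
\]
which are disjoint in $\Omega$.
By the Mayer--Vietoris sequence, for some $B$ we have $u=v_1+v_2$, where $v_j$ is an analytic solution on $(\Omega\cap B)\setminus\Gamma_j$.

\smallskip\noindent
(ii) For $\delta>0$ small and $\lambda\in[0,\delta]\cup i[0,\delta]$, set
\[
g(w,\lambda)=(\partial_wv_1)(w,\lambda^2)+2\lambda\,(\partial_xv_1)(w,\lambda^2).
\]
The equations give $\partial_\lambda g=\partial_wg$ on both segments.
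If $a\in\C$ is small and $\re a+\im a<0$, the points $(a-\lambda,\lambda^2)$ stay in $(\Omega\cap B)\setminus\Gamma_1$. Therefore
\[
g(a-\delta,\delta)=g(a,0)=g(a-i\delta,i\delta).
\]
Let $a\to0$. The right-hand side is bounded, because $(-i\delta,-\delta^2)\in\Omega\setminus\Gamma_1$.
On the other hand, $v_2$ is analytic near $(-\delta,\delta^2)$ and $u(w,\lambda^2)=(w-\lambda)^{-1}+(w+\lambda)^{-1}$. Hence the left-hand side is $-2/a^2+O(1)$, a contradiction.
\end{example}

\appendix
\section{Appendix: analytic families of cones}

Generic Lipschitz triviality of complex analytic families is due to Mostowski \cite{Mo85}. We need only the following weaker statement, which has a short proof.

\begin{proposition}\label{pr:lip}
Let $V\subset T^*X$ be a closed $\C^\times$-conic analytic subset.
There is a nowhere dense closed analytic subset $S\subset X$ with the following property.
Each $z_0\notin S$ has a coordinate neighborhood and a constant $C$ such that, for $z,z'$ in this neighborhood and $0\neq\zeta\in V_z$, there exists $\zeta'\in V_{z'}$ with
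\[
|\zeta'-\zeta|\leq C\,|z'-z|\,|\zeta|.
\]
\end{proposition}

\begin{proof}
(i) Stratify the projectivization $W\subset P^*X$ by its iterated singular loci.
Let $\Lambda$ be the union of the closures of the conormal bundles of the strata. It is a closed conic Lagrangian analytic set.
Since $\pi\colon P^*X\to X$ is proper, the set
\[
\Lambda'=\{(z;\alpha)\in T^*X\,;\ \pi^*\alpha\in\Lambda_w\text{ for some }w\text{ over }z\}
\]
is closed, conic, analytic and isotropic \cite[Prop.~8.3.11]{KS90}.
Its projectivization has dimension at most $n-1$. Let $S$ be the image of this projectivization in $X$.

\smallskip\noindent
(ii) Let $K$ be a closed ball of radius $4\delta$, centered at $z_0$ and disjoint from $S$.
By compactness, there is a constant $C_0$ such that $\operatorname{dist}(\pi^*\alpha,\Lambda_w)\geq|\alpha|/C_0$ for all $w\in W$ over $K$ and all $\alpha$.
By duality, at such a point every tangent vector $e$ of $X$ lifts to a vector tangent to the stratum, of norm at most $C_0|e|$.

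\smallskip\noindent
(iii) Let $z,z'$ be at distance $<\delta$ from $z_0$, and let $d$ be the Fubini--Study distance.
On the compact part of $W$ over $K$, minimize the function
\[
(y,[\eta])\mapsto|y-z'|+\frac{1}{2C_0}\,d([\eta],[\zeta]).
\]
The minimum is at most $|z-z'|<2\delta$, so it is attained over an interior point $y$ of $K$.
If $y\neq z'$, lift the unit vector pointing from $y$ to $z'$ as in (ii). Moving in the stratum in that direction decreases the function at a rate at least $1/2$, which is impossible.
Hence $y=z'$ and $d([\eta],[\zeta])\leq2C_0|z-z'|$.
Take for $\zeta'$ the orthogonal projection of $\zeta$ on $\C\eta$.
\end{proof}

\end{document}
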